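\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Sym{{\rm Sym}}
\def\Alt{{\rm Alt}}
\def\diam{{\rm diam}}
\def\Fix{{\rm Fix}}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cZ{\mathcal Z}
\def\no{\noindent}
\def\pf{\no{\it Proof. }$\;\;$}
\def\hal{\hfill$\square$\par\vskip 2mm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{Generators of large order and the diameter of alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a connected Cayley graph of $\Alt(n)$ or $\Sym(n)$ has
diameter polynomial in $n$ as soon as one of its generators has order
greater than $n^{1+\epsilon}$. We deduce Babai's conjecture for all
generating sets of these groups with at least $\exp((\log n)^6)$ elements.
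The proof shows that a set of permutations which grows slowly must gain
transitivity quickly, and ends with a product theorem for highly
transitive sets.
\end{abstract}

The subject of this paper is the alternating case of Babai's conjecture
\cite{BS92}. Write $\diam(G,A)$ for the diameter of the Cayley graph of $G$
with respect to a generating set $A$.

\vspace{2mm}
\no {\bf Conjecture } {\it There is an absolute constant $c$ such that
$\diam(G,A)\le n^c$ whenever $A$ generates $G=\Alt(n)$ or $\Sym(n)$.}
\vspace{2mm}

Liebeck, Nikolov and Shalev \cite{LNS} posed a companion problem, in which
a finite simple group is to be written as a short product of arbitrary
conjugates of $A$. They approached it through the product theorems
\cite{BGT,PS} that prove Babai's conjecture in bounded rank. Their problem
has since been solved by Gill, Lifshitz, Pyber and Szab\'o \cite{GLPS} and
Lifshitz \cite{Li}, using random conjugates. In the diameter problem every
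conjugating element must itself be a short word in $A$.

The best published general bound is
$\exp(O((\log n)^4\log\log n))$, due to Helfgott and Seress \cite{HS}; see
\cite{He} for another approach and \cite{EMST} for a recent account.
Polynomial bounds are known for random generators \cite{BH,HSZ} and for
very dense sets \cite{KL}. They are also known when some non-identity
generator fixes at least $37\%$ of the points, by the extension in
\cite{Bam} of a theorem of Babai, Beals and Seress \cite{BBS}. Our main
result needs only a mild condition on the order of one generator.

\begin{theorem}\label{main}
For every $\epsilon>0$ there is $c=c(\epsilon)$ with the following
property. If $A$ generates $G=\Alt(n)$ or $\Sym(n)$ and contains an element
of order greater than $n^{1+\epsilon}$, then $\diam(G,A)\le n^c$.
\end{theorem}

Almost all permutations have order $\exp((\frac12+o(1))(\log n)^2)$
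\cite{ET}. So for almost all $g$, the Conjecture holds for \emph{every}
generating set containing $g$. It also holds for all generating sets above
a quasipolynomial size.

\begin{cor}\label{large}
There is an absolute constant $c$ such that if $A$ generates $G=\Alt(n)$ or
$\Sym(n)$ and $|A|\ge\exp((\log n)^6)$, then $\diam(G,A)\le n^c$.
\end{cor}

\pf We use Babai's splitting argument \cite{Ba}, as in \cite{Py,HS}. We may
assume that $n$ is large. By \cite[Lemma 2.6]{Bam}, a ball $B$ of
polynomial radius supports a random element $u$ which takes any pair of
distinct points to any such pair with probability at least $1/(2n^2)$.
Write $B^i_{(w)}$ for the set of elements of $B^i$ fixing a tuple $w$, and
put $m=\lceil 5(\log n)^2/\log\log n\rceil$.

Suppose that $w$ has length less than $m$, and that
$|xB^4_{(w)}|<(1-\frac1{2m})n$ for all points $x$. With probability at
least $1/(4m)$, the element $u$ takes a given pair of distinct points to a
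pair $(z,z')$ with $z'\notin zB^4_{(w)}$. Hence some $O(m\log n)$ elements
$u_i\in B$ together do this for all pairs. If $a\in B^2$ fixes all the
tuples $wu_i^{-1}$, then $a^{u_i}\in B^4_{(w)}$ for all $i$, and so $a=1$.
Thus $|B|\le n^{O(m^2\log n)}$, contrary to hypothesis.

We can therefore choose the entries of an $m$-tuple $w$ one at a time so
that $|wB^{4m}|\ge(1-\frac1{2m})^mn^m>n^m/2$. Some $m$-set occurs in
$wB^{4m}$ in more than $m!/2$ orders. So $B^{8m}$ induces more than half of
$\Sym(m)$ on the entries of $w$, and $B^{16m}$ induces all of it. By
Landau's theorem $\Sym(m)$ has an element of order
$\exp((1+o(1))\sqrt{m\log m})>n^2$. Now apply Theorem \ref{main} to
$B^{16m}$. \hal

We do not prove the Conjecture in full. By these results it is equivalent
to the assertion that, for large $n$, some word of polynomial length has
order greater than $n^2$. It is also equivalent to the assertion that some
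ball of polynomial radius has $\exp((\log n)^6)$ elements. Words of length
at most $n^m$ are $m$-transitive, so with $m$ as above we obtain
$\diam(G,A)\le\exp(O((\log n)^3/\log\log n))$ for every generating set.
\medskip

The rest of the paper proves Theorem \ref{main}. We raise a ball $B$ to
successive powers and follow two quantities: $\log|B|$, and the length $s$
of the tuples which $B$ can mix. If the first does not grow, we find many
elements which agree, or nearly agree, on a large set of points. From these
we deduce that $s$ grows by a constant factor (Propositions \ref{dense} and
\ref{sparse}). Once $s$ is a power of $n$, the first quantity has to grow
(Proposition \ref{product}).

We begin with notation and some reductions. Throughout, $n$ is large,
$\Omega=\{1,\dots,n\}$, and permutations act on the right. The letter $B$
denotes a symmetric subset of $\Sym(n)$ containing $1$, and $b=\log|B|$.
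We write $H$ for Shannon entropy and $I$ for mutual information. For any
tuple $w$, the orbit--stabilizer theorem for sets \cite{HS} gives
\begin{equation}\label{os}
|B^2_{(w)}|\ge |B|/|wB|,\qquad |B^i_{(w)}|\cdot|wB^j|\le|B^{i+j}|.
\end{equation}
In such formulae a set of points is regarded as a tuple.

Call a non-identity permutation \emph{small} if it fixes at least $0.4n$
points. By the main theorem of \cite{Bam}, a generating set containing a
non-identity element which moves at most $0.63n$ points has diameter
$n^{O(1)}$. So it is enough to find a small element of polynomial length.
We say that $B$ is \emph{$C$-stable} if $B^C$ has no small element and
$|B^C|\le|B|^{1+1/C}$.

Let $\Omega^{(s)}$ be the set of $s$-tuples of distinct points. We always
have $s\le n^{1/4}$, so $n^s/|\Omega^{(s)}|\le1+n^{-1/2}$. Functions are
real, inner products refer to uniform probability measure, and
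$(a\phi)(z)=\phi(za)$. For a random permutation $u$, let $\|u\|_s$ be the
norm of the operator $\E u$ on the functions of mean zero on
$\Omega^{(s)}$. This is non-decreasing in $s$, unchanged by inverting $u$,
and submultiplicative on independent products. If $\|u\|_s=0$ we call $u$
\emph{$s$-uniform}; on any $s$ points, $u$ and $u^{-1}$ then behave like
uniformly random permutations. We call $B$ \emph{$s$-good} if some
$s$-uniform $u$ lies in $B$ with probability at least $1-n^{-2s}$. In that
case $B$ is $s$-transitive, and conditioning on $u\in B$ gives a random
element of $B$ with $\|u\|_s\le2n^{-2s}$. The converse below is an argument
of Alon and Lovett \cite{AL}.

\begin{lem}\label{exact}
If $B$ supports a random element $u$ with $\|u\|_s\le n^{-5s}$, then $B$ is
$s$-good.
\end{lem}

\pf Let $\mu$ be the density of $u$ relative to uniform measure on
$\Sym(n)$. Let $\mu_0$ be the part of its Fourier expansion coming from the
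nontrivial irreducible constituents $\rho$ of $\mathbb R^{\Omega^{(s)}}$.
Then $|\mu_0|\le\sum(\dim\rho)^2\|u\|_s\le n^{-3s}$. So
$(\mu-\mu_0+n^{-3s})/(1+n^{-3s})$ is the density of an $s$-uniform element,
and it is at least $\mu/(1+n^{-3s})$. \hal

Let $\cH_j$ be the space of functions on $\Omega^j$ which vanish off
$\Omega^{(j)}$ and sum to zero in each coordinate. The constituents of
$\mathbb R^{\Omega^{(s)}}$ are the Specht modules $S^\lambda$ with
$\lambda_1\ge n-s$. Those of $\cH_j$ are the ones with $\lambda_1=n-j$, and
these have dimension at least $\binom{n-j}{j}\ge(n/2j)^j$. In particular
$\|u\|_s$ is the largest norm of $\E u$ on $\cH_1,\dots,\cH_s$.

We shall need a few conjugates to generate a group with a large orbit. An
\emph{arrow} of a permutation $y$ is a pair $(x,xy)$. Let
$n/2\le|\Omega'|\le n$. A law $\nu$ on $\Sym(\Omega')$ \emph{imitates a
class on $k$ arrows} if there is a conjugation-invariant law $\nu'$ with
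two properties. First, all permutations in its support move the same
proportion $p\ge\frac12$ of $\Omega'$. Secondly, the probabilities under
$\nu$ and $\nu'$ of having any $k$ or fewer prescribed arrows differ by at
most $n^{-5k}$. For example, if $B$ is $3k$-good and $y$ moves at least
half the points, then the set of conjugates $y^B$ supports such a law. Part
(ii) below uses path counting in the manner of Broder and Shamir
\cite{BrS}.

\begin{lem}\label{orbit}
There are absolute constants $K_0,q_0$ such that the following hold if
$\nu$ imitates a class on $k\ge2$ arrows.

{\rm (i)} Suppose that a proportion $\mu\ge\frac12$ of $\Omega'$ lies in
orbits of size at least $K\ge K_0$ of some group. Adjoining
$O(\log(2\log n/\log K))$ suitable elements of the support of $\nu$ gives a
group with an orbit of size at least $(\mu-0.05)|\Omega'|$.

{\rm (ii)} If $k\ge\log n$, then some $q_0$ elements of the support of
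$\nu$ generate a group with an orbit of size at least $0.9|\Omega'|$.
\end{lem}

\pf (i) Let $y$ have law $\nu$. Under $\nu'$, a prescribed arrow between
distinct points has probability $p/(|\Omega'|-1)$. Two disjoint such arrows
have probability at most $1+O(1/n)$ times the square of this. So for
disjoint sets $S,T$, the variance of $|Sy\cap T|$ is at most a constant
times its mean. If $K\ge n^{0.8}$, Chebyshev's inequality shows that with
probability $1-O(n^{-0.2})$ the element $y$ joins every two orbits of size
at least $K$.

If $K<n^{0.8}$, cut these orbits into cells of size between $K$ and $2K$,
and mark $\lceil K^{0.1}\rceil$ points in each cell. With probability
$1-O(K^{-0.05})$, at least a tenth of the marked points of a given cell are
sent into other cells, no two into the same one. So for some $y$ we may
replace $K$ by $K^{1.05}$, losing a proportion $O(K^{-0.05})$ of the
points. Iterate this; the total loss is below $0.05$ if $K_0$ is large.

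(ii) Let $y_1,\dots,y_q$ be independent with law $\nu$, where $q$ is a
large constant, and put $L=\lceil(\log n)/100\rceil$. Fix a point $x$.
Consider the $N=q(q-1)^{L-1}$ positive words of length $L$ with no two
adjacent letters equal. Let $Z$ count those in which every letter moves the
current point, starting from $x$.

Follow two words with longest common prefix of length $t$. At each new step
the point moves with probability $p+O(L/n)$, and it moves to a point
already seen with probability $O(L/n)$. So both words are counted with
probability $p^{2L-t}+O(L^2/n)$. If they are distinct, they are both
counted and end at the same point with probability $O(L^2/n)$. Hence
$\E Z\sim Np^L\ge n$ and $\E Z^2\le(1+O(1/q))(\E Z)^2$. Moreover, the
expected number of pairs of counted words with a common endpoint is at most
$n^{-0.95}(\E Z)^2$. By Cauchy--Schwarz, the orbit of $x$ has size at least
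$n^{0.9}$ with probability at least $0.99$. Now apply (i). \hal

Suppose that $\langle y_1,\dots,y_q\rangle$ has an orbit of size at least
$0.4n$, containing $x_0$. An element which centralizes the $y_i$ and fixes
$x_0$ fixes this orbit pointwise. So if $B^{2i}$ has no small element, then
\begin{equation}\label{inj}
h\mapsto(y_1^h,\dots,y_q^h,x_0h)\quad\hbox{is injective on }B^i.
\end{equation}
In particular, if $i=1$, all $y_j$ lie in $y^B$ and $|B|\ge n^2$, then
\begin{equation}\label{class}
|y^{B^2}|\ge|B|^{1/(2q)}.
\end{equation}

Our first proposition is a product theorem with bounded products. Its last
step is the ``creation'' argument of Helfgott and Seress \cite{HS}. The
earlier steps allow that argument to be applied with no logarithmic loss.

\begin{prop}\label{product}
For every $0<\alpha<\frac14$ there is $C$ such that, for large $n$, no
$\lceil n^\alpha\rceil$-good set is $C$-stable.
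\end{prop}

\pf Put $k=\lceil n^\alpha\rceil$, $\theta=\alpha/(10q_0)$ and
$\gamma=\alpha/10$. Suppose that $B$ is $k$-good and $C$-stable, with $C$
large. Note that $b\ge\frac12k\log n$.

{\it Step 1: choice of a set $\Sigma$.} Let $X$ be uniform on $B$. For
$\Sigma\subseteq\Omega$, the \emph{fibre} of $X$ is the set of elements of
$B$ agreeing with $X$ on $\Sigma$. The expected logarithm of its size is
$r(\Sigma)=b-H(X|_\Sigma)$. Adding a point to $\Sigma$ lowers this by at
most $\log n$. Let $\Sigma_p$ contain each point independently with
probability $p$, and put $h(p)=\E r(\Sigma_p)$. Then
$0\le-h'\le n\log n$, and $-h'$ is non-increasing by submodularity of
entropy.

Choose $p$ with $h(p)=\theta b$, and put $p^+=p+\theta b/(2n\log n)$. Then
$h(p^+)\ge\theta b/2$. Distinct elements of $B$ differ at $0.6n$ points or
more. So $p^+<0.41$ and $h(p^+)\le b|B|\exp(-0.6p^+n)$, whence
$p^+n\le2b$. Therefore
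\[
p/p^+\le1-\theta/(4\log n),\qquad pn\ge(1-\theta)b/\log n.
\]
By the Efron--Stein inequality, $r(\Sigma_p)$ and $r(\Sigma_{p^+})$ have
variance at most $2b(\log n)^2=o(b^2)$. Write $\Sigma=\Sigma_p$ and
$R=|B|/|\Sigma B|$. By (\ref{os}) we have $|B^8_{(\Sigma)}|\le|B|^{1/C}R$
and $\log R\le r(\Sigma)\le\log R+b/C$. So with probability $1-o(1)$,
\begin{equation}\label{R}
R\ge|B|^{\theta/2},\qquad
|B^8_{(\Sigma)}|\le|B|^{1/C}R\le|B|^{2\theta},\qquad|\Sigma|\sim pn.
\end{equation}

{\it Step 2: with probability $1-o(1)$, the set $B^4_{(\Sigma)}$ supports a
law $\nu$ imitating a class on $\lceil\log n\rceil$ arrows of
$\Omega'=\Omega\setminus\Sigma$.} Let $\Sigma^+=\Sigma_{p^+}$. With
probability $1-o(1)$ we have $r(\Sigma^+)>0$, and then we choose
$1\ne a=a(\Sigma^+)\in B^2_{(\Sigma^+)}$. Let $u$ be an independent
$k$-uniform element witnessing that $B$ is $k$-good. Realize $\Sigma$ by
keeping each point of $\Sigma^+u$ with probability $p/p^+$. Then $a^u$
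fixes $\Sigma$ pointwise.

Consider the event that $a$ is defined, moves a prescribed number of
points, and $a^u$ has at most $\lceil\log n\rceil$ prescribed arrows.
Expand its probability given $\Sigma$ in the $p$-biased Fourier basis. For
fixed $\Sigma^+$, a coefficient of degree at most $k/2$ involves $u^{-1}$
at no more than $k$ points. So it is unchanged when $u$ is made uniform on
$\Sym(n)$. Thinning $\Sigma^+u$ multiplies coefficients of degree $i$ by at
most $(p/p^+)^{i/2}$. So for either choice of $u$, the terms of degree
above $k/2$ have total norm at most $(p/p^+)^{k/4}\le\exp(-n^{\alpha/2})$.

There are $n^{O(\log n)}$ such events. Hence for almost all $\Sigma$, all
their conditional probabilities are within $\exp(-n^{\alpha/3})$ of those
for uniform $u$, and also $\P(u\notin B\mid\Sigma)\le n^{-k}$. For uniform
$u$, the law of $a^u$ given $\Sigma$ is invariant under conjugation by
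$\Sym(\Omega')$. We obtain $\nu$ by conditioning on $u\in B$ and on the
most likely number of moved points.

{\it Step 3: let $\Sigma$ satisfy {\rm(\ref{R})} and the conclusion of Step
2, and let $Y$ be uniform on a fibre $\cA$ of size at least $R/n$. Then the
average of $H(xY)$ over $x\in\Omega'$ is at least $(1-\gamma)\log n$.}
Suppose not. After a right translation, $\cA\subseteq B^2_{(\Sigma)}$. Call
a pair $(x,z)$ in $\Omega'$ \emph{heavy} if
$\P(xY=z)\ge n^{\gamma/2-1}$. Each point occurs in at most
$n^{1-\gamma/2}$ heavy pairs in either position. By Markov's inequality a
random arrow of $Y$ is heavy with probability at least $\gamma/2$. Let
$\cA'$ consist of the elements of $\cA$ in which the proportion of heavy
arrows is at least $\gamma/4$. Then $|\cA'|\ge\gamma|\cA|/4$.

Let $Q$ be a large constant depending on $\gamma$. Take $Y\in\cA$ and
$Y_1,\dots,Y_Q\in\cA'$, and let $y_1,\dots,y_Q$ be independent with law
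$\nu$. Put $t_i=Y_i^{-1}y_i^{-1}Y\in B^8_{(\Sigma)}$. Say that $i$
\emph{votes} for $(x,z)$ if $xy_i\ne x$ and $(xy_i,zt_i^{-1})$ is heavy.
If $z=x'Y$ then $zt_i^{-1}=x'y_iY_i$. So the votes for $(x,z)$ are
independent. Each has probability at least $\gamma/10$ if $x'=x$, and
$O(n^{-\gamma/2})$ otherwise. Hence with probability at least $0.999$, the
point $xY$ is the only $z$ for which $(x,z)$ gets $\gamma Q/20$ votes or
more. With probability at least $\frac12$ this holds for $99\%$ of the
points $x\in\Omega'$.

In that event the $y_i$ and $t_i$ determine $Y$, as there are no small
elements in $B^4$. They then determine the $Y_i$ too. Fixing suitable
$y_i$, we get $\frac12|\cA||\cA'|^Q\le(|B|^{1/C}R)^Q$. So
$\log R\le Qb/C+O(Q\log n)$, contradicting (\ref{R}).

{\it Step 4.} The fibre of $X$ has size less than $R/n$ with probability at
most $1/n$. So Step 3 gives $-h'(p)\ge(1-2\gamma)n\log n$, and hence
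$b-h(p)\ge(1-2\gamma)pn\log n$. Fix a typical $\Sigma$, of size $j$. Then
$|\Sigma B|\ge n^{(1-3\gamma)j}$ and $j\ge b/(2\log n)\ge k/4$. There are
at most $n^j/j!$ sets of size $j$. So the number of elements of $B^2$
stabilizing $\Sigma$ setwise is at least
\[
j!\,n^{-3\gamma j}\ge n^{\alpha j/2}\ge|B|^{\alpha/4}.
\]
By Lemma \ref{orbit}(ii), some $y_1,\dots,y_{q_0}\in B^4_{(\Sigma)}$
generate a group with an orbit of size at least $n/2$. Their conjugates by
the elements just counted lie in $B^8_{(\Sigma)}$. So (\ref{inj}) and
(\ref{R}) give $|B|^{\alpha/4}\le n|B|^{2q_0\theta}=n|B|^{\alpha/5}$, which
is false. \hal
\medskip

In the second part of the proof we increase $s$. There are two arguments,
and the first applies when many elements have many fixed points. As in
Gowers' work on quasirandom groups \cite{Go}, it rests on the absence of
invariant subspaces of small dimension.

\begin{prop}\label{dense}
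There is an absolute constant $C_0$ for which the following holds, with
$\omega(\theta)=\theta^{C_0}$. Let
$(\log\log n)^{-2}\le\theta\le\frac12$ and $C=\lceil\theta^{-C_0}\rceil$.
Let $10\le s\le n^{\omega(\theta)}$ and
$n^{-\omega(\theta)}\le\delta\le\delta_*\le0.7$. Suppose that $B$ is
$8$-good and that

{\rm (a)} $\log|B^C|\le b/\theta$;

{\rm (b)} each non-identity element of $B^C$ fixes at most $\delta_*n$
points;

{\rm (c)} at least $|B|^\theta$ elements of $B^5$ fix $\delta n$ points or
more;

{\rm (d)} $B$ supports a random element $u_0$ with $\|u_0\|_s\le\delta^s$.

\no Then $B^C$ supports a random element $W$ with
$\|W\|_{\lfloor1.1s\rfloor}\le\delta_*^{4s}$.
\end{prop}

\pf Call a quantity \emph{moderate} if it lies between $\theta^{O(1)}$ and
$\theta^{-O(1)}$, with absolute implied constants. We choose $C_0$ larger
than all such constants that arise. Below, $u,u_1,u_2,\dots$ are
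independent $8$-uniform elements conditioned to lie in $B$.

{\it Step 1: there are a moderate $C_1$ and a set $U$ with
$|U|\ge\delta^{C_1}n$ and $|B^7_{(U)}|\ge|B|^{\theta/4}$.} Let $y$ be
uniform on the elements in (c). Let $Z_1,Z_2,\dots$ be independent copies
of $y^u$, and put $h(i)=H(Z_1\cdots Z_i)$. Then $h(1)\ge\theta b$. By (a)
there is $i\le3/\theta^2$ with $h(i+1)-h(i)\le\theta b/2$. Write
$Z=Z_{i+1}$ and $Y=Z_1\cdots Z_iZ$. Then
\[
H(Z\mid Y)=h(i)+h(1)-h(i+1)\ge\theta b/2.
\]
Applying Chebyshev's inequality to one factor at a time, we have
$|\Fix(Y)|\ge\delta^{i+1}n/2$ with probability $1-o(\theta^2)$. A given
arrow between distinct points belongs to $Z$ with probability at most
$2/n$. So the expected number of points of $\Fix(Y)$ moved by $Z$ is at
most $2$. With probability at least $1-\theta^2/10$, then, $\Fix(Y)$ is as
large as stated and $Z$ moves at most $100/\theta^2$ of its points. The
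complementary event contributes at most $\theta b/10+1$ to $H(Z\mid Y)$.
Hence for some value of $Y$ there are at least $|B|^{\theta/3}$ such
elements $Z$. Each fixes a random half of $\Fix(Y)$ with probability at
least $3^{-100/\theta^2}$. A suitable half serves as $U$.

{\it Step 2: covering tuples by translates of $U$.} Put
\[
t=\lceil80/\theta^2\rceil,\qquad\kappa=\delta_*^{1/(40t)},\qquad
\gamma=1/(640t),\qquad\tau=\delta^{s/\gamma}.
\]
Let $\pi$ be the density of $U^{(s)}$ in $\Omega^{(s)}$. For a moderate
$K$, the product $v\in B^K$ of $K$ independent copies of $u_0$ has
$\|v\|_s\le\pi\tau/2$. So any subset of $\Omega^{(s)}$ of density at least
$\tau$ meets some $U^{(s)}v$ in density at least $\pi\tau/2$. Choosing
greedily, we find $v_1,\dots,v_N\in B^K$ with $N\le2/(\pi\tau)$ such that
all but a proportion $\tau$ of $\Omega^{(s)}$ is \emph{covered}, that is,
lies inside some $Uv_i$. The same then holds for shorter tuples.

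By (a) there is a moderate $T$ with $|B^{T+K+7}|\le|B^T||B|^{\theta/20}$.
Let $X$ be uniform on $B^T$. By (\ref{os}) and Step 1,
$|Uv_iB^T|\le|B^T||B|^{-\theta/5}$. Define the \emph{$i$-fibre} of $X$ to
be the set of elements of $B^T$ agreeing with $X$ on $Uv_i$. Then
\begin{equation}\label{fib}
\P\big(\hbox{the $i$-fibre of $X$ has size less than }|B|^{\theta/10}\big)
\le|B|^{-\theta/10}.
\end{equation}

{\it Step 3: let $Y$ be uniform on $\cA\subseteq B^T$, where
$|\cA|\ge|B|^{\theta/20}$. Call $(x,z)$ heavy if
$\P(xY=z)\ge n^{-1/(2t)}$. Then a random arrow of $Y$ is heavy with
probability at most $\kappa$.} Suppose not. Let $\cA'$ consist of the
elements of $\cA$ in which the proportion of heavy arrows is at least
$\kappa^2$. Then $|\cA'|\ge\kappa|\cA|/2$. Fix $Y_1,\dots,Y_t\in\cA'$ and
put $P=Y_1u_1Y_2\cdots u_{t-1}Y_t$. A \emph{heavy path} is a sequence of
heavy pairs $(x_i,z_i)$, $1\le i\le t$, with $x_{i+1}=z_iu_i$. The
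trajectory of a random point $x$ through the product $P$ is a heavy path
with probability at least $(1-o(1))\kappa^{2t}$.

Suppose some other heavy path $(x_i',z_i')$ leads from $x$ to $xP$, and let
$i$ be the last index with $z_i'\ne z_i$. Then $(z_i'u_i,z_iu_iY_{i+1})$ is
heavy. Given $u_1,\dots,u_{i-1}$ there are at most $n^{i/(2t)}$ candidates
for $z_i'$, and each has probability at most $2n^{1/(2t)-1}$ of satisfying
this. So a second path exists with probability at most $2tn^{-1/2}$.

Let $D$ be the set of $x$ whose trajectory is the unique heavy path from
$x$ to $xP$. We have shown that $\E|D|\ge\delta_*^{1/10}n$. Hence
$|D|\ge\delta_*^{1/5}n$ with probability at least $1/n$. Fix the $u_i$ so
that this holds for at least $|\cA'|^t/n$ sequences $(Y_i)$. If two such
sequences have the same product $P$, they have the same trajectories on the
intersection of their sets $D$. By (b) this intersection has size at most
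$\delta_*n$. By Cauchy--Schwarz, at most
$1/(\delta_*^{2/5}-\delta_*)\le n$ of the sequences share a product. So
$|B^C|\ge|\cA'|^t/n^2\ge|B|^{4/\theta}2^{-t}n^{-3}$, contrary to (a).

{\it Step 4: two consequences.} Reveal the images under $X$ of $s$
independent random points, one at a time. With probability at least
$\frac12$ the points are covered and at least $|B|^{\theta/10}$ candidates
for $X$ remain throughout, by (\ref{fib}). So by Step 3, each image has
conditional entropy at least $(1-\kappa)(\log n)/(4t)$. With (a), this
shows that $b$ is at least a moderate multiple of $s\log n$. In particular
$|B|^{-\theta/10}\le\tau$.

Next let $Y$ be uniform on $\cA\subseteq B^T$ with
$|\cA|\ge|B|^{\theta/10}$, and let $x'$ be uniform on $\Omega^{k'}$, where
$k'\ge s/4$. Reveal $x'Y$ one entry at a time. Call a step a success if
fewer than $|B|^{\theta/20}$ candidates for $Y$ remained before it, or if
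it divides their number by at least $n^{1/(2t)}$. Whatever the past, a step
fails with probability at most $\kappa$. Put $z=\kappa^{1/2}-\kappa$. For a
suitable moderate $\gamma_1$, the probability of fewer than $\gamma_1k'$
successes is at most
$z^{-\gamma_1k'}(\kappa+z)^{k'}\le\kappa^{k'/4}\le\delta_*^{\gamma s}$. So
there is a moderate $\gamma'$ such that, outside an event of probability
$\delta_*^{\gamma s}$,
\begin{equation}\label{spread}
|\{\tilde Y\in\cA:x'\tilde Y=x'Y\}|\le n^{-\gamma's}|\cA|.
\end{equation}

{\it Step 5.} Let $s<J\le1.1s$ and $k=\lfloor s/2\rfloor$. Write elements
of $\Omega^J$ as $(w,x)$ with $x\in\Omega^k$, and put
$\phi_w(x)=\phi(w,x)$. Let $V$ be a space of functions on $\Omega^k$, and
let $\Pi_V$ project each $\phi_w$ orthogonally onto $V$. We claim that for
every unit vector $\phi\in\cH_J$,
\begin{equation}\label{schur}
\|\Pi_V\,\E v\phi\|^4\le(2k/n)^k\dim V+\|v\|_s^2.
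\end{equation}
The projection $\Pi_{\cH_k}$ fixes $\phi$ and commutes with $\Sym(n)$.
Taking adjoints, it suffices to bound $\|\E v^{-1}\xi\|^4$, where
$\xi=\Pi_{\cH_k}\Pi_V\psi$ and $\|\psi\|\le1$. Regard $\xi$ as a matrix
with rows indexed by $w$, scaled so that its norm is the Hilbert--Schmidt
norm. It has rank at most $\dim V$, and its rows lie in $\cH_k$. Put
$S=(\xi^{\rm T}\xi)^{1/2}$, a function on $\Omega^{2k}$. The singular value
decomposition and Cauchy--Schwarz give
$\langle a\xi,\xi\rangle^2\le\langle aS,S\rangle$ for every permutation
$a$. Take $a=\tilde vv^{-1}$, with $\tilde v$ an independent copy of $v$.
As $2k\le s$, we obtain
\[
\|\E v^{-1}\xi\|^4\le\|\E v^{-1}S\|^2\le\|\bar S\|^2+\|v\|_s^2,
\]
where $\bar S$ is the average of $S$ over $\Sym(n)$. Now $\bar S$ is an
invariant positive operator on $\cH_k$ of trace at most $(\dim V)^{1/2}$.
Its eigenspaces in $\cH_k$ have dimension at least $(n/2k)^k$. This proves
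(\ref{schur}).

{\it Step 6.} Let $\phi,\phi'\in\cH_J$ be unit vectors, and put
$\Phi=\E v\phi$. We estimate
\begin{equation}\label{corr}
\langle\phi,\E v^{-1}X\phi'\rangle=\E\,\Phi(w,x)\phi'(wX,xX).
\end{equation}
Write $x=(x',x'')$, where $(w,x')$ has length $s$; then $x'$ has length at
least $s/4$. If $w$ is covered, choose $i=i(w)$ with $w$ inside $Uv_i$, and
let $\cA$ be the $i$-fibre of $X$. Call $(X,w,x')$ \emph{exceptional} if
$w$ has distinct entries and is not covered, or if (\ref{spread}) fails for
$Y=X$. This has probability at most $\delta_*^{\gamma s}+2\tau$.

Let $f(w,x')$ be the norm of $\Phi(w,x',\cdot)$, and define $f_0$ likewise
from $\phi$. Then $f\le\E vf_0$. On $\Omega^{(s)}$ the right-hand side is a
constant, at most $1+n^{-1/2}$, plus a function of norm at most $\tau$. By
Cauchy--Schwarz, the exceptional event contributes at most
$(1+n^{-1/2})(\delta_*^{\gamma s}+2\tau)^{1/2}+\tau$ to (\ref{corr}).

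For each fibre $\cA$, let $M_\cA$ be the matrix with entries
$\P(xX=z\mid X\in\cA)$, those at which (\ref{spread}) fails being replaced
by $0$. It is a contraction with entries at most $n^{-\gamma's}$. Let $R_i$
be the average of $M_\cA M_\cA^{\rm T}$ over the $i$-fibre of $X$. Then
$0\le R_i\le1$, and $R_i$ has trace at most $n^{k-\gamma's}$. As $wX$ is
constant on $\cA$, the remainder of (\ref{corr}) is at most
$(\E\langle R_{i(w)}\Phi_w,\Phi_w\rangle)^{1/2}$, the average being
restricted to covered $w$.

Let $V$ be spanned by the eigenvectors of the $R_i$ with eigenvalue at
least $\tau$. Then
\[
(2k/n)^k\dim V\le N\tau^{-1}s^sn^{-\gamma's}\le\tau,
\]
by the bounds on $s$ and $\delta$. So (\ref{schur}) bounds the remainder by
$(\|\Pi_V\Phi\|^2+\tau)^{1/2}\le2\tau^{1/4}$. Altogether (\ref{corr}) is at
most $(1+n^{-1/2})\delta_*^{\gamma s/2}+5\tau^{1/4}\le\delta_*^{\gamma s/4}$.
The same bound holds for $J\le s$, because of the factor $v^{-1}$. Take $W$
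to be a product of $16/\gamma$ independent copies of $v^{-1}X$. \hal
\medskip

We turn to the opposite situation. Call $B$ \emph{$\theta$-thin} if fewer
than $|B|^\theta$ elements of $B^2$ fix $n^{1-\omega(\theta)}$ points or
more. Here a much smaller set can take the place of $U$, and we only need
approximate agreement on it.

\begin{lem}\label{key}
Given $0<\theta,\eta\le\frac14$, there are $\beta,\gamma>0$ and $C$ with
the following property. Let $B$ be $C$-stable, $\theta$-thin and $s$-good,
where $C\le s\le n^\gamma$. Let $Z$ be uniform on a set $\cZ\subseteq B^6$,
and let $F\subseteq\Omega$ have size $f\ge n^\eta$. Suppose that

{\rm (a)} $H(xZ)\le\beta\log n$ for all $x\in F$;

{\rm (b)} $|\Gamma\cZ|\le|\cZ||B|^{-4\theta}$ for every tuple $\Gamma$ of
length at most $0.8s$.

\no Then $B^C$ is $\lceil(1+\gamma)s\rceil$-good.
\end{lem}

\pf Write $\omega=\omega(\theta)$, and put
\[
d=\lfloor s/4\rfloor,\quad k=\lfloor\eta s/1000\rfloor,\quad
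m=\lfloor\omega k/100\rfloor,\quad\beta=10^{-5}\omega\eta.
\]
Let $u,u_1,u_2,v$ be $s$-uniform elements witnessing that $B$ is $s$-good,
and let $X$ be uniform on $B$. Take all of these, and $Z$, independent. We
show that $W=u_1^{-1}u^{-1}Xu_2$ has $\|W\|_{s+m}\le n^{-\omega k/40}$. As
$W\in B^4$ with probability at least $1-3n^{-2s}$, Lemma \ref{exact} then
applies to a bounded power of $B$.

The operator $\E W$ vanishes on $\cH_J$ for $J\le s$, so let $s<J\le s+m$.
Take unit vectors $\phi_0,\phi_0'\in\cH_J$, and put $\phi=\E u_1\phi_0$ and
$\phi'=\E u_2\phi_0'$. Write elements of $\Omega^J$ as $(w,x)$ with
$w=(\Gamma,\Delta)$, where $x\in\Omega^k$ and $\Delta\in\Omega^d$. Then $w$
has length at most $s$, and $\Gamma$ has length at most $s-d$. By Jensen's
inequality and $s$-uniformity,
\[
\|\phi\|_\infty^2\le2n^m,\qquad\|\phi_w\|^2\le2,\qquad\|\phi'_w\|^2\le2.
\]
Put $\psi=u\phi$ and $c(w)=\langle\psi_w,X\phi'_{wX}\rangle$, where $X$
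acts here on functions of $x$. Then
$\langle\phi_0,\E W\phi_0'\rangle=\E c(w)$ with $w$ uniform. So it suffices
to prove that $\E c(w)^2\le n^{-\omega k/20}$.

{\it Step 1: moving $\Delta$ into a translate of $F$.} Keep $\Gamma$
uniform, but take $\Delta=\Delta_0v$, with $\Delta_0$ uniform on $F^d$. The
probability of each $w$ with distinct entries is at worst halved, and
$c(w)=0$ for all other $w$. Let $L(\Delta_0)$ be the set of values that
$\Delta_0Z$ takes with probability at least $n^{-2\beta d}$. By (a) and
Markov's inequality, $\Delta_0Z\in L(\Delta_0)$ with probability at least
$\frac12$, whatever the values of the other variables. So at the cost of a
factor $4$ in all, we may use the new law of $w$ and restrict to this
event.

Put $t=Z^{-1}vX$, and condition on $u,v,\Gamma,\Delta_0,t$ and $\Gamma X$.
Then $X$ is uniform on a set, which we call its \emph{cell}; it does not
depend on $u$ or $\Delta_0$. On our event, $wX=(\Gamma X,\Delta_0Zt)$ lies
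in a known set of size at most $n^{2\beta d}$. Let $\tilde X$ be an
independent element of the cell, and put $a=X\tilde X^{-1}$. For each fixed
$w'$, the conditional expectation satisfies
\[
\E\langle\psi_w,X\phi'_{w'}\rangle^2
=\big\langle\E(X^{-1}\psi_w)^{\otimes2},(\phi'_{w'})^{\otimes2}\big\rangle
\le2\big(\E\langle\psi_w,a\psi_w\rangle^2\big)^{1/2}.
\]
Sum over $w'$ and remove the conditioning. The quantity to be bounded is at
most
\begin{equation}\label{four}
8n^{2\beta d}\big(\E\langle\psi_w,a\psi_w\rangle^2\big)^{1/2}.
\end{equation}

Fix $\Gamma$ and $v\in B$. Then $t\in B^8$ and
$\Gamma X=(\Gamma v^{-1})Zt$. By (b), the pair $(t,\Gamma X)$ takes at most
$|B|^{1+1/C-4\theta}|\cZ|$ values as $(Z,X)$ ranges over $\cZ\times B$. So
the cell has size less than $|B|^{2\theta}$ with probability at most
$|B|^{-\theta}$. By thinness, $a$ fixes fewer than $n^{1-\omega}$ points,
except with probability at most
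$2|B|^{-\theta}+n^{-2s}\le n^{-\omega k}$.

{\it Step 2: averaging over $u$ and $\Delta_0$.} For
$\mathbf x=(x^1,x^2,x^3,x^4)\in(\Omega^k)^4$, put
\[
\Psi_{\mathbf x}(\Delta)=\E_u\prod_{r=1}^4\phi\big((\Gamma,\Delta,x^r)u\big),
\qquad\hbox{so that}\quad|\Psi_{\mathbf x}|\le4n^{2m}.
\]
Put $\zeta=(n/f)1_{Fv}-1$. For $S\subseteq\{1,\dots,d\}$ define
\[
Y_{S,\mathbf x}=\E_{\Delta\in\Omega^d}\,\Psi_{\mathbf x}(\Delta)
\prod_{i\in S}\zeta(\Delta_i).
\]
Given $v,\Gamma$ and $a$, the mean of $\langle\psi_w,a\psi_w\rangle^2$ is
the average of $\sum_SY_{S,\mathbf x}$ over
$\mathbf x=(x,xa,\tilde x,\tilde xa)$, with $x,\tilde x$ independent and
uniform on $\Omega^k$.

First let $|S|>d/2$, and fix $\Gamma$ and $\mathbf x$. As $2d\le s$, the
mean of $Y_{S,\mathbf x}^2$ over $v$ is the same as if $Fv$ were a
uniformly random set of size $f$. This is at most $n+1$ times the mean
obtained when points are chosen independently with probability $f/n$. In
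that model, two tuples $\Delta,\Delta'\in\Omega^{(d)}$ contribute only if
their entries indexed by $S$ form the same set. Since $\Psi_{\mathbf x}$
vanishes off $\Omega^{(d)}$,
\[
\E Y_{S,\mathbf x}^2\le16(n+1)n^{4m}(d/f)^{|S|}\le n^{-40k}.
\]
There are $n^{4k}$ choices of $\mathbf x$, and $2^d=n^{o(k)}$. Hence
\[
\E\sum_{|S|>d/2}\max_{\mathbf x}|Y_{S,\mathbf x}|\le n^{-k}.
\]

Now let $|S|\le d/2$. Fix the entries of $\Delta$ indexed by $S$, and
average $\Psi_{\mathbf x}$ over the others, taking their images under $u$
as new variables. The result involves $u$ at no more than
$s-d+d/2+4k\le s$ points, so we may take $u$ uniform on $\Sym(n)$.

Call $\mathbf x$ \emph{free} if at least $k/2$ entries of $x^1$ occur in
none of $x^2,x^3,x^4$. In that case fix the new variables, and the images
of all the points involved other than these entries. Let $Q$ be the set of
these images, so that $|Q|\le s$. The images of the free entries are then
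uniform and distinct in $\Omega\setminus Q$, and they occur in just one
factor $\phi$. Since $\phi\in\cH_J$, summing any coordinate over
$\Omega\setminus Q$ gives minus its sum over $Q$. So the average has
absolute value at most $4n^{2m}(2s/n)^{k/2}$. (We may assume that the
entries of $x^1$ are distinct and avoid $\Gamma$ and the fixed entries of
$\Delta$, since otherwise $\Psi_{\mathbf x}=0$.) As $\E|\zeta|\le2$, it
follows that
\[
|Y_{S,\mathbf x}|\le2^{d+2}n^{2m}(2s/n)^{k/2}\quad\hbox{if $\mathbf x$ is
free,}\qquad|Y_{S,\mathbf x}|\le2^{d+2}n^{2m}\quad\hbox{always.}
\]

Suppose that $a$ fixes fewer than $n^{1-\omega}$ points. Reveal $\tilde x$,
and then the entries of $x$ in turn. Call an entry bad if it is fixed by
$a$, or occurs in $\tilde x$ or $\tilde xa$, or is the image of an earlier
entry under $a^{\pm1}$. Each entry is bad with conditional probability at
most $2n^{-\omega}$. If $x$ has distinct entries and
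$(x,xa,\tilde x,\tilde xa)$ is not free, then at least $k/4$ entries are
bad. This has probability at most $2^k(2n^{-\omega})^{k/4}$.

Collecting these estimates gives
$\E\langle\psi_w,a\psi_w\rangle^2\le n^{-\omega k/5}$. As
$2\beta d\le\omega k/100$, the expression (\ref{four}) is at most
$n^{-\omega k/20}$, as required. \hal

The sets $\cZ$ and $F$ will come from the cycles of our generator.

\begin{prop}\label{sparse}
Given $0<\eta\le\frac14$ and $0<\theta_1\le\frac18$, there are
$0<\theta_2\le\theta_1$, $\gamma>0$ and $C$ with the following property.
Let $g$ be a permutation such that $g^\ell$ has a cycle of length at least
$n^\eta$ for every $1\le\ell\le n$. Let $B$ contain $g^i$ for all
$|i|\le n^2$. Suppose that $B$ is $C$-stable, $\theta_1$-thin,
$\theta_2$-thin and $s$-good, where $C\le s\le n^\gamma$. Then $B^C$ is
$\lceil(1+\gamma)s\rceil$-good.
\end{prop}

\pf Let $F_\ell$ be the set of points on cycles of $g$ of length $\ell$,
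and let $K_\ell$ be the set of elements of $B^6$ centralizing $y=g^\ell$.
We first claim that for every tuple $z$,
\begin{equation}\label{count}
|\{\Delta:\Delta\hbox{ has entries in }F_\ell,\ z\in\Delta B\}|
\le|K_\ell||B|^{1/C}.
\end{equation}
For each such $\Delta$ choose $h_\Delta\in B$ with $\Delta h_\Delta=z$. The
elements $h=h_\Delta a$ with $a\in B^2_{(z)}$ are all distinct, and
$y^h\in B^7_{(z)}$. The map $h\mapsto y^h$ is at most $|K_\ell|$-to-one on
$B^3$. So (\ref{count}) follows from (\ref{os}).

Take a cycle $F$ of $g^\ell$ of length at least $n^\eta$. The restriction
to $F$ of an element of $K_\ell$ is determined by the image of one point.
So some $\cZ_\ell\subseteq K_\ell$ of size at least $|K_\ell|/n$ consists
of elements agreeing on $F$. The pair $(\cZ_\ell,F)$ satisfies (a) of Lemma
\ref{key} for any $\beta$.

Now let $\beta$ be given by that lemma for $\theta_1$ and $\eta$. Put
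$\sigma=\min(\beta,1)/100$, $\theta_3=10^{-5}\sigma^2$ and
$\theta_2=\min(\theta_1,\theta_3/120)$. We verify the hypotheses of Lemma
\ref{key} in each of three cases.

{\it Case 1: $s\log n>\theta_3b$.} Choose $\ell$ with $f=|F_\ell|$ maximal.
There are at most $\sqrt{2n}$ cycle lengths, so $f\ge\sqrt{n/2}$. As $B$ is
$s$-transitive, (\ref{count}) gives $|K_\ell|\ge\frac12f^s|B|^{-1/C}$.
Elements of $K_\ell$ preserve the set of points on cycles of $g^\ell$ of a
given length $i$. That set lies in the union of the $F_{ie}$ with $e$
dividing $\ell$, so it has size at most $fn^{o(1)}$. Hence
$|\Gamma\cZ_\ell|\le f^{0.85s}$ whenever $\Gamma$ has length at most
$0.8s$, and
\[
|\cZ_\ell|/|\Gamma\cZ_\ell|\ge n^{s/25}|B|^{-1/C}\ge|B|^{4\theta_2}.
\]
So Lemma \ref{key} applies with $\theta_2$.

From now on $s\log n\le\theta_3b$. Choose $\ell$ to maximize
$\ell^2|F_\ell|$, and put $f=|F_\ell|$. Then
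\begin{equation}\label{weight}
|F_{\ell'}|\le f(\ell/\ell')^2\quad\hbox{for all }\ell'.
\end{equation}
Summing over $\ell'$ gives $n\le2f\ell^2\le2f^3$.

{\it Case 2: $|K_\ell|\ge|B|^{3\theta_3}$.} Here
$|\cZ_\ell|/|\Gamma\cZ_\ell|\ge|K_\ell|n^{-s}\ge|B|^{2\theta_3}$, and again
the lemma applies with $\theta_2$.

{\it Case 3: $|K_\ell|<|B|^{3\theta_3}$.} Let $X$ be uniform on $B$, and
let $x_1,x_2,\dots$ be independent and uniform on $F_\ell$. Put $z_i=x_iX$
and $D_j=(x_i,z_i)_{i\le j}$. The sequence
$\lambda(j)=H(z_{j+1}\mid x_{j+1},D_j)$ is non-increasing and lies in
$[0,\log n]$. Put $M=\lceil4\theta_3b/(\sigma\log n)\rceil$, and choose
$j_0\le M/\sigma$ with $\lambda(j_0)-\lambda(j_0+M)\le\sigma\log n$.

By (\ref{count}), the points $x_i$ with $j_0<i\le j_0+M$ have joint entropy
at most $4\theta_3b$ given their images. By the chain rule there is $j$
with $j_0\le j<j_0+M$ and
\[
H(x_{j+1}\mid z_{j+1},\dots,z_{j_0+M},D_j)\le\sigma\log n.
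\]
Omit $z_{j+2},\dots,z_{j_0+M}$ from the conditioning. The entropy rises by
at most the information, given $D_j$, between $(x_{j+1},z_{j+1})$ and these
later pairs. By exchangeability, that information is
$\lambda(j)-\lambda(j_0+M-1)$. Write $D=D_j$, and let $P_D(\cdot\mid z)$ be
the law of $x_{j+1}$ given $D$ and $z_{j+1}=z$ (any law on $F_\ell$ if this
is undefined). For an independent uniform $x\in F_\ell$, we have shown that
\begin{equation}\label{pred}
\E[-\log P_D(x\mid xX)]\le2\sigma\log n,\qquad
I(X;D)\le j\log n\le b/1000.
\end{equation}

Thus $x$ can nearly be recovered from $xX$. We use the powers of $g$ to
reverse the direction. Take five independent copies $(X_r,D^r)$ of $(X,D)$,
and independent integers $i_r$ uniform on $[1,n^2]$. Put
$t_r=X_r^{-1}g^{-i_r}X\in B^3$ and $\cD=(i_r,t_r,D^r)_{r\le5}$. The five
triples are independent given $X$, so
\[
I(X;\cD)\le5\big(\log|B^3|-H(X_1\mid D^1)\big)\le b/100.
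\]
For $x\in F_\ell$ and $z\in\Omega$ define a score, depending only on $\cD$,
by
\[
S(x,z)=\prod_{r=1}^5P_{D^r}(xg^{i_r}\mid zt_r^{-1}).
\]
If $z=x'X$ then $zt_r^{-1}=x'g^{i_r}X_r$. Taking $x'=x$, we get
$\E[-\log S(x,xX)]\le10\sigma\log n$ from (\ref{pred}).

Now let $x'\in F_{\ell'}$, where $\ell'/\ell=p/q$ in lowest terms. Let
$\pi_r(x,x')$ be the mean over $i_r$ of the $r$th factor of $S(x,x'X)$.
Then $\sum_x\pi_r(x,x')=1$. Given $x'g^{i_r}$, the point $xg^{i_r}$ takes
$q$ values, each with probability at most $2/q$. So $\pi_r(x,x')\le2/q$,
and (\ref{weight}) gives
\[
\E\sum_{x,z}S(x,z)\le\sum_{p,q\ge1}f(q/p)^2(2/q)^4<44f.
\]
By Gibbs' inequality, $H(x,xX\mid\cD)\le10\sigma\log n+\log(44f)$. Since
$x$ is independent of $\cD$, we conclude that
$H(xX\mid x,\cD)\le11\sigma\log n$.

Given $\cD$, the element $X$ is uniform on a subset $\cZ$ of $B$. By
Markov's inequality we can fix $\cD$ so that $|\cZ|\ge|B|^{3/4}$, and so
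that the average over $x\in F_\ell$ of the entropy of $xX$ is at most
$22\sigma\log n$. Let $F$ consist of the points of $F_\ell$ where this
entropy is at most $\beta\log n$. Then $|F|\ge f/2\ge n^\eta$. Also
$|\cZ|/|\Gamma\cZ|\ge|B|^{3/4}n^{-s}\ge|B|^{4\theta_1}$. So Lemma \ref{key}
applies with $\theta_1$. \hal
\medskip

\no{\it Proof of Theorem \ref{main}. }$\;\;$ We may assume that
$\epsilon\le1$ and that $n$ is large. Let $g\in A$ have order greater than
$n^{1+\epsilon}$. Put $\theta_*=1/(2q_0)$. Choose a small constant
$\eta\le\min(\epsilon/3,\omega(\theta_*))$, subject to one more condition
below. Choose $\theta_1\le\frac18$ with $\omega(\theta_1)<\eta/2$, and let
$\theta_2$ be given by Proposition \ref{sparse}.

Let $s$ be a large constant. The lazy random walk on a minimal generating
subset of $A$ mixes on $\Omega^{(s)}$ in polynomial time
\cite[Lemma 2.6]{Bam}. So by Lemma \ref{exact} there is a ball $B$ of
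polynomial radius which is $s$-good and contains $g^i$ for all
$|i|\le n^2$.

We repeatedly replace $B$ by a power $B^C$, and call $C$ the \emph{cost}.
We stop when a small element appears, and we must show that the product of
the costs is $n^{O(1)}$. Suppose that a proposition cannot be applied
because its upper bound on $|B^C|$ fails. Then we pass to $B^C$. This
multiplies $\log|B|$ by at least $1+1/C$ with $C$ constant or, in the case
of Proposition \ref{dense}, by at least $1/\theta$ with
$C=\lceil\theta^{-C_0}\rceil$. Either way the cost is at most a bounded
power of the gain. Since $\log|B|\le n\log n$, all such steps together have
polynomial cost. It remains to account for the other steps.

{\it Stage 1: making $B$ $3\lceil\log n\rceil$-good.} We show that an
$s$-good set with $s<3\lceil\log n\rceil$ can be made
$\lceil(1+\gamma)s\rceil$-good, for a constant $\gamma>0$, at cost
$(\log n)^{O(1)}$. Only $O(\log\log n)$ such steps are needed.

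Suppose first that $g$ satisfies the hypothesis of Proposition
\ref{sparse}. If $B$ is $\theta_1$-thin and $\theta_2$-thin, apply that
proposition. If $B$ is not $\theta_i$-thin, apply Proposition \ref{dense}
with $\theta=\theta_i$, $\delta=n^{-\omega(\theta_i)}$ and $\delta_*=0.4$.
Then apply Lemma \ref{exact} to a product of $O(\log n)$ copies of $W$.

Otherwise some $y_0=g^\ell$ with $\ell\le n$ has all its cycles shorter
than $n^\eta$. For a permutation $y$, let $K(y)$ be the largest $K$ such
that at least half the points lie on cycles of length at least $K$. For
some $e\le K(y)$, the power $y^e$ fixes at least $n/(2K(y))$ points.
Starting with $y_0$, pass to such a power repeatedly, and stop at the first
step in which the new value of $K$ is at least the square root of the old
one. We obtain $y=g^i$, with $1\le i\le n^{1+2\eta}$, which fixes at least
$n/(2K^2)$ points, where $K=K(y)\le n^\eta$.

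If $K<K_0$, then $y^{K_0!}$ fixes half the points. It is not the identity,
as $K_0!\,i<n^{1+\epsilon}$, so it is small. If $K\ge K_0$, then Lemma
\ref{orbit}(i) and (\ref{class}) give $|y^{B^2}|\ge|B|^\theta$ with
$1/\theta=O(\log(2\log n/\log K))$. If $\eta$ is small enough, then
$3\log K/\log n\le\omega(\theta)$; this is the remaining condition on
$\eta$. So Proposition \ref{dense} applies with $\delta=K^{-3}$ and
$\delta_*=0.4$, and we finish the step with Lemma \ref{exact} as before.

{\it Stage 2: reaching $s\ge n^\alpha$, for a small constant $\alpha>0$.}
Let $\delta(B)$ be the larger of $n^{-\eta}$ and the greatest proportion of
points fixed by a non-identity element of $B$. This does not decrease as
$B$ grows, and it is below $0.4$ until we stop. We maintain the condition
that $B$ supports some $u$ with $\|u\|_s\le\delta(B)^s$. Let $C'$ be a
large constant. If $\delta(B^{C'})>\delta(B)^{1/2}$, we pass to $B^{C'}$;
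this can happen only $O(\log\log n)$ times. So assume that
$\delta(B^{C'})\le\delta(B)^{1/2}$.

Suppose that some $1\ne y\in B$ fixes $\delta(B)n$ points. By Stage 1,
Lemma \ref{orbit}(ii) and (\ref{class}), we have
$|y^{B^2}|\ge|B|^{\theta_*}$. Apply Proposition \ref{dense} with
$\theta=\theta_*$, $\delta=\delta(B)$ and $\delta_*=\delta^{1/2}$. This
replaces $s$ by $\lfloor1.1s\rfloor$ at constant cost.

Otherwise every non-identity element of $B$ fixes fewer than $n^{1-\eta}$
points. If some $g^\ell$ with $\ell\le n$ had all its cycles shorter than
$n^\eta$, then some $g^{\ell e}\in B$ with $1\le e<n^\eta$ would fix more
than $n^{1-\eta}$ points. It would then be the identity, contrary to the
order of $g$. So $g$ satisfies the hypothesis of Proposition \ref{sparse}.
The set $B^{\lceil5/\eta\rceil}$ is $s$-good by Lemma \ref{exact}. It is
$\theta_1$-thin and $\theta_2$-thin because
$\delta(B^{C'})\le n^{-\eta/2}$. So Proposition \ref{sparse} multiplies $s$
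by a constant greater than $1$, at constant cost. In all, $O(\log n)$ steps
of constant cost bring $s$ up to $n^\alpha$.

{\it Stage 3.} At a further cost $O(\log n)$, Lemma \ref{exact} makes $B$
$\lceil n^\alpha\rceil$-good. By Proposition \ref{product}, each
replacement of $B$ by $B^C$ now produces a small element or multiplies
$\log|B|$ by at least $1+1/C$. So a small element appears within
$O(\log n)$ steps. It has polynomial length in $A$, and the theorem follows
from \cite{Bam}. \hal

\begin{thebibliography}{99}

\bibitem{AL} N. Alon and S. Lovett, Almost $k$-wise vs.\ $k$-wise
independent permutations, and uniformity for general group actions,
{\it Theory Comput.} {\bf 9} (2013), 559--577.

\bibitem{Ba} L. Babai, On the order of doubly transitive permutation
groups, {\it Invent. Math.} {\bf 65} (1982), 473--484.

\bibitem{BBS} L. Babai, R. Beals and \'A. Seress, On the diameter of the
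symmetric group: polynomial bounds, {\it Proc. 15th ACM--SIAM Symposium on
Discrete Algorithms} (2004), 1108--1112.

\bibitem{BH} L. Babai and T. P. Hayes, Near-independence of permutations
and an almost sure polynomial bound on the diameter of the symmetric group,
{\it Proc. 16th ACM--SIAM Symposium on Discrete Algorithms} (2005),
1057--1066.

\bibitem{BS92} L. Babai and \'A. Seress, On the diameter of permutation
groups, {\it European J. Combin.} {\bf 13} (1992), 231--243.

\bibitem{Bam} J. Bamberg, N. Gill, T. P. Hayes, H. A. Helfgott,
\'A. Seress and P. Spiga, Bounds on the diameter of Cayley graphs of the
symmetric group, {\it J. Algebraic Combin.} {\bf 40} (2014), 1--22;
arXiv:1205.1596.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, Approximate subgroups of
linear groups, {\it Geom. Funct. Anal.} {\bf 21} (2011), 774--819.

\bibitem{BrS} A. Broder and E. Shamir, On the second eigenvalue of random
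regular graphs, {\it Proc. 28th IEEE Symposium on Foundations of Computer
Science} (1987), 286--294.

\bibitem{EMST} S. Eberhard, E. Maini, L. Sabatini and G. Tracey, Diameter
bounds for arbitrary finite groups and applications, arXiv:2604.15303.

\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, On some problems of a statistical
group-theory I, {\it Z. Wahrscheinlichkeitstheorie Verw. Gebiete} {\bf 4}
(1965), 175--186.

\bibitem{GLPS} N. Gill, N. Lifshitz, L. Pyber and E. Szab\'o, Initiating
the proof of the Liebeck--Nikolov--Shalev conjecture, arXiv:2408.07800.

\bibitem{Go} W. T. Gowers, Quasirandom groups, {\it Combin. Probab.
Comput.} {\bf 17} (2008), 363--387.

\bibitem{He} H. A. Helfgott, Growth in linear algebraic groups and
permutation groups: towards a unified perspective, arXiv:1804.03049.

\bibitem{HS} H. A. Helfgott and \'A. Seress, On the diameter of permutation
groups, {\it Ann. of Math.} {\bf 179} (2014), 611--658.

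\bibitem{HSZ} H. A. Helfgott, \'A. Seress and A. Zuk, Random generators of
the symmetric group: diameter, mixing time and spectral gap, {\it J.
Algebra} {\bf 421} (2015), 349--368.

\bibitem{KL} P. Keevash and N. Lifshitz, Sharp hypercontractivity for
symmetric groups and its applications, arXiv:2307.15030.

\bibitem{LNS} M. W. Liebeck, N. Nikolov and A. Shalev, Product
decompositions in finite simple groups, {\it Bull. London Math. Soc.}
{\bf 44} (2012), 469--472.

\bibitem{Li} N. Lifshitz, Completing the proof of the
Liebeck--Nikolov--Shalev conjecture, arXiv:2408.10127.

\bibitem{Py} L. Pyber, On the orders of doubly transitive permutation
groups, elementary estimates, {\it J. Combin. Theory Ser. A} {\bf 62}
(1993), 361--366.

\bibitem{PS} L. Pyber and E. Szab\'o, Growth in finite simple groups of Lie
type, {\it J. Amer. Math. Soc.} {\bf 29} (2016), 95--146.

\end{thebibliography}
\end{document}
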